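\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,a4wide}
\usepackage[colorlinks,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{question}{Question}
\newcommand{\W}{\mathscr W}
\newcommand{\HH}{\mathcal H}
\newcommand{\BB}{\mathcal B}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Sobolev Estimates and Plurisubharmonic Exhaustions]{Sobolev Estimates and Plurisubharmonic Exhaustions in Bergman Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the plurisubharmonic functions whose existence is forced by Sobolev estimates for the Bergman projection on a smooth bounded pseudoconvex domain in $\mathbb C^2$. We first show that if the projection is bounded on $W^k$, then the Diederich-Forn\ae ss index exceeds $\min\{k/(k+1),1/2\}$. We then show that it exceeds $k/(k+1)$ for every $k$ when the weakly pseudoconvex points have measure zero, so that on such domains exact regularity is equivalent to index one. Finally, we construct domains with compact $\bar\partial$-Neumann operator whose index is arbitrarily close to $1/2$ and whose closure has no Stein neighbourhood basis. In particular, the constant $1/2$ is optimal.

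\medskip
\noindent Keywords: Bergman projection, Diederich-Forn\ae ss index, $\bar\partial$-Neumann operator, Poincar\'e inequality, Stein neighbourhood basis

\medskip
\noindent 2020 Mathematics Subject Classification: 32A25, 32W05, 32U10, 32T20.
\end{abstract}

\maketitle

\section{Introduction}

Estimates in Bergman theory have two sources: plurisubharmonic (psh) weights and inequalities from real analysis. The second source is developed by Chen and Xiong \cite{CX}. They let the Hardy inequality on a planar domain take the place of a subharmonic weight, and obtain estimates involving powers of the boundary distance $\delta_\Omega$ for the canonical solution of $\bar\partial u=v$ and for the Bergman kernel. In the plane the two sources are closely tied, for Ancona \cite{Ancona} showed that the Hardy inequality is equivalent to the existence of a strong barrier. Our purpose is to find out whether real estimates still produce psh functions in two complex variables.

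Let $\Omega\subset\mathbb C^2$ be a bounded pseudoconvex domain with $C^\infty$ boundary, $P$ its Bergman projection and $W^k(\Omega)$ the $L^2$ Sobolev space of real order $k$. The \emph{Diederich-Forn\ae ss index} is
\[
\eta(\Omega):=\sup\left\{\eta\in(0,1): -(-\rho)^\eta\text{ is psh on }\Omega\text{ for some smooth defining function }\rho\right\}.
\]
It is always positive (cf. \cite{DF1}). Berndtsson-Charpentier \cite{BC} proved that
\begin{equation}\label{eq:weighted}
\int_\Omega|Pf|^2\delta_\Omega^\alpha\le C\int_\Omega|f|^2\delta_\Omega^\alpha,\ \ \ \forall\,f\in L^2(\Omega)
\end{equation}
for $0<\alpha<\eta(\Omega)$, and that $P$ is bounded on $W^k(\Omega)$ for $0\le k<\eta(\Omega)/2$. After work of Kohn \cite{Kohn99} and Harrington \cite{Harrington}, Liu-Straube \cite{LS} proved that if $\eta(\Omega)=1$, then $P$ is \emph{exactly regular}, i.e., bounded on $W^k(\Omega)$ for all $k\ge0$.

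As far as we know, the opposite direction has been treated only for special domains, the basic case being Barrett's theorem \cite{Barrett} on the worm domains of \cite{DF2}. We have the following general converse.

\begin{theorem}\label{th:general}
Let $\Omega\subset\mathbb C^2$ be a smooth bounded pseudoconvex domain. If $P$ is bounded on $W^k(\Omega)$ for some $k>0$, then
\[
\eta(\Omega)>\min\left\{\frac k{k+1},\frac12\right\}.
\]
\end{theorem}

\begin{corollary}\label{cor:weighted}
If \eqref{eq:weighted} holds for some $0<\alpha<1$, then $\eta(\Omega)>\alpha/(\alpha+2)$.
\end{corollary}

Let $\W\subset\partial\Omega$ be the set of weakly pseudoconvex points. The number $1/2$ disappears under a mild condition on $\W$.

\begin{theorem}\label{th:null}
Let $\Omega\subset\mathbb C^2$ be a smooth bounded pseudoconvex domain such that $\W$ has surface measure zero. If $P$ is bounded on $W^k(\Omega)$ for some $k>0$, then $\eta(\Omega)>k/(k+1)$.
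\end{theorem}

Together with the theorem of Liu-Straube, this characterizes exact regularity on such domains.

\begin{corollary}\label{cor:iff}
If\/ $\W$ has surface measure zero, then $P$ is exactly regular if and only if $\eta(\Omega)=1$.
\end{corollary}

For the worm domain $\Omega_\beta$, the set $\W$ is an annulus and $\eta(\Omega_\beta)=\pi/(2\beta)$ (cf. Liu \cite{Liu}). In this case Theorem \ref{th:null} says that $P$ is unbounded on $W^k$ for $k\ge\pi/(2\beta-\pi)$, which is exactly Barrett's theorem.

One may expect Corollary \ref{cor:iff} to hold without any condition on $\W$. A related problem concerns compactness of the $\bar\partial$-Neumann operator $N$ on $(0,1)$-forms, which implies exact regularity (cf. \cite{KN,StraubeBook}). Catlin's property (P) gives compactness, and by Sibony \cite{Sibony} it also gives a Stein neighbourhood basis for $\overline\Omega$. Straube \cite[\S\,2.1]{StraubeICM} proposed to study whether compactness itself has such consequences. Both matters are settled by the following

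\begin{theorem}\label{th:example}
For every $\eps>0$ there exists a smooth bounded pseudoconvex domain $\Omega\subset\mathbb C^2$ such that
\begin{enumerate}
\item[$(1)$] $N$ is compact, and in particular $P$ is exactly regular;
\item[$(2)$] $1/2<\eta(\Omega)<1/2+\eps$;
\item[$(3)$] all pseudoconvex neighbourhoods of\/ $\overline\Omega$ contain a fixed nonempty open subset of\/ $\mathbb C^2\setminus\overline\Omega$.
\end{enumerate}
\end{theorem}

Thus Theorem \ref{th:general} is optimal for every $k\ge1$, and the infimum of $\eta(\Omega)$ over exactly regular domains in $\mathbb C^2$ is precisely $1/2$.

The proofs use a family of real second order operators $A_s$ on $\partial\Omega$. A positive strict supersolution of $A_s$ on $\W$ gives $\eta(\Omega)>s/(s+1)$; this is a form of the criterion of Liu \cite{Liu} and Yum \cite{Yum}. We add a nonlocal term to $A_s$, chosen so that the new operator satisfies Kato's inequality and is Fredholm when $P$ is regular. The number $1/2$ corresponds to $s=1$, and it comes from the fact that the transpose of $A_s$ is $A_{1-s}$. Reduction to the boundary and conjugation by powers of the Laplacian are also the starting point of Christ's work \cite{Christ} on the worm domains.

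The example is a worm with a dense family of strictly pseudoconvex ``holes'' of small capacity. Such sets were used by Matheos \cite{Matheos} and Christ-Fu \cite{CF}, and the idea of deriving compactness from the holonomy around the holes comes from \cite{CF}. For Hartogs domains the holonomy is commutative, and Christ-Fu showed that in the smooth case compactness is then equivalent to (P). Our holonomy consists of noncommuting affine maps. Lemma \ref{lm:gap} on these maps is inspired by the expanders of Alon-Lubotzky-Wigderson \cite{ALW}. We also mention that Wang-Yuan-Zhang \cite{WYZ} recently found a Reinhardt domain in $\mathbb C^3$ with compact $N$ and an analytic disc in the boundary.

Our method needs an estimate without loss of derivatives, so it leaves open the following

\begin{question}
Is $\eta(\Omega)\ge1/2$ whenever $P$ maps $C^\infty(\overline\Omega)$ into itself?
\end{question}

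\section{Boundary operators and the Diederich-Forn\ae ss index}\label{sec:index}

Let $\rho$ be a smooth defining function and $M:=\partial\Omega$. Write $\partial_j=\partial/\partial z_j$, $\rho_j=\partial_j\rho$ and $\HH_f(Z,Z')=\sum f_{j\bar k}Z^j\overline{Z'^k}$. Near $M$ we set
\[
L:=\rho_2\partial_1-\rho_1\partial_2,\ \ \ \nu:=\frac{\rho_{\bar1}\partial_1+\rho_{\bar2}\partial_2}{|\rho_1|^2+|\rho_2|^2},\ \ \ T:=\frac{\nu-\bar\nu}2,
\]
\[
\lambda:=\HH_\rho(L,L),\ \ \ a:=\HH_\rho(L,\nu).
\]
The fields $L$, $\bar L$, $T$ span $\mathbb CTM$, and $\nu\rho=\det(L,\nu)=1$. Since $\lambda\ge0$ on $M$, both $\lambda|_M$ and its differential vanish on $\W=M\cap\{\lambda=0\}$. The components $L^j$ of $L$ satisfy
\begin{equation}\label{eq:basic}
\sum_j(\bar LL^j)\partial_j=\bar aL-\lambda\nu,
\end{equation}
for the two sides agree when applied to $\rho$ and have the same determinant with $\nu$. Hence
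\begin{equation}\label{eq:bracket}
[L,\bar L]=2\lambda T+a\bar L-\bar aL,\ \ \ \ \HH_f(L,L)=\bar LLf-\bar aLf+\lambda\nu f.
\end{equation}
Applying $L$ to $\bar\nu\rho=1$ gives $\bar\partial\rho([T,L])=-a/2=a\,\bar\partial\rho(T)$, that is
\begin{equation}\label{eq:TL}
[T,L]\equiv aT\mod L,\bar L.
\end{equation}
The divergence of the left side of \eqref{eq:basic} is $-2\det(\rho_{j\bar k})=2|a|^2-2\lambda\HH_\rho(\nu,\nu)$. Thus
\begin{equation}\label{eq:normal}
\bar\nu\lambda=\nu\lambda=L\bar a-2|a|^2\ \ \ \text{on }\W.
\end{equation}
In particular, $L\bar a$ is real on $\W$.

For $s\in\mathbb R$ we define the following operators on $M$:
\[
L_s:=L+sa,\ \ \ \bar L_s:=\bar L+s\bar a,\ \ \ A_s:=\frac12\left(\bar L_{s-1}L_s+L_{s-1}\bar L_s\right).
\]
The field $L$ is divergence free for the measure $dS/|\nabla\rho|$, so the transpose of $L_s$ is $-L_{-s}$ and the transpose of $A_s$ is $A_{1-s}$. By \eqref{eq:bracket},
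\begin{equation}\label{eq:factor}
\bar L_{s-1}L_s=A_s-\lambda T+\frac s2(\bar La-L\bar a).
\end{equation}
For a real function $h$ we have $A_0h=\HH_h(L,L)-\lambda\re\nu h$ and
\begin{equation}\label{eq:exp}
A_se^{sh}=se^{sh}\left(A_0h+\re L\bar a-|a|^2+s|Lh+a|^2\right).
\end{equation}

The next result is essentially contained in \cite{Liu,Yum}. We prove it because the exact form of $A_s$ matters later.

\begin{proposition}\label{prop:DF}
Let $s>0$ and $\eta=s/(s+1)$.
\begin{enumerate}
\item[$(1)$] If $h$ is smooth and $-(-\rho e^h)^\eta$ is psh on $\Omega$ near $p\in\W$, then $A_se^{sh}(p)\le0$.
\item[$(2)$] If $A_su<0$ on $\W$ for some positive $u\in C^\infty(M)$, then $\eta(\Omega)>\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\delta=-\rho$ and $\Phi=-\log\delta-h$. The function $-e^{-\eta\Phi}$ is psh if and only if the Hermitian form $\Theta(Z):=\HH_\Phi(Z,Z)-\eta|Z\Phi|^2$ is nonnegative. For $Z=\xi_1L+(\xi_2+\xi_1Lh)\delta\nu$,
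\[
\Theta(Z)=\left(\frac\lambda\delta-|a|^2-\HH_h(L,L)\right)|\xi_1|^2+|\xi_2+\xi_1(Lh+a)|^2-\eta|\xi_2|^2+O(\delta|\xi|^2).
\]
Let $p\in M$ be the projection of the base point along the flow of $\nu+\bar\nu$. Expanding at $p$ and completing the square, we get
\[
\Theta(Z)=\left(\frac{\lambda(p)}\delta-q(p)\right)|\xi_1|^2+(1-\eta)\left|\xi_2+\frac{Lh+a}{1-\eta}\,\xi_1\right|^2+O(\delta|\xi|^2),
\]
where $q=\re\nu\lambda+|a|^2+\HH_h(L,L)+s|Lh+a|^2$. By \eqref{eq:normal} and \eqref{eq:exp}, $A_se^{sh}=se^{sh}q$ on $\W$. This proves (1).

For (2), write $u=e^{sh}$. Then $q<0$ near $\W$, so $\lambda(p)/\delta-q(p)$ has a positive lower bound on $M$ for small $\delta$. Hence $-e^{-\eta\Phi}$ is psh near $M$. Composing it with a smooth convex nondecreasing function which is the identity near $0$ and constant to the left of a small negative number, we obtain $\eta(\Omega)\ge\eta$. The inequality is strict because the hypothesis persists when $s$ is slightly increased.
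\end{proof}

\section{Real inequalities and a priori estimates on the boundary}

\subsection{Sobolev-Morrey type inequalities}

In this section and the next, $|\nabla\rho|=1$ on $M$. Let $\Delta$ be the Laplace-Beltrami operator of $M$ and $\Lambda:=(R^2-\Delta)^{1/2}$, where $R\ge1$ will be fixed below. Write $\|u\|_t=\|\Lambda^tu\|_{L^2}$ for the norm of $H^t=H^t(M)$, and $\Psi^m$ for the classical pseudodifferential operators of order $m$. Set
\[
S^t:=\{u\in H^t:Lu,\bar Lu\in H^t\},\ \ \ \ S^t_*:=H^t+LH^t+\bar LH^t,
\]
with the graph norm and the quotient norm. The space $S^t_*$ is dual to $S^{-t}$. An operator in $\Psi^m$ maps $S^t$ to $S^{t-m}$ and $S^t_*$ to $S_*^{t-m}$. By Friedrichs' lemma, $e^{\eps\Delta}u\to u$ in $S^t$ as $\eps\to0$. Thus smooth functions are dense in $S^t$, and nonnegative elements are limits of nonnegative smooth functions.

\begin{lemma}\label{lm:Morrey}
If $t>1/2$, then for $u\in C^\infty(M)$ and $\eps>0$,
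\[
\sup_M|u|\lesssim\|u\|_{S^t},\ \ \ \ \|u\|_{-t}\le\eps\|u\|_{S^{-t}}+C_\eps\|u\|_{L^1}.
\]
\end{lemma}

\begin{proof}
Write $L=X_1+iX_2$ and $\Phi_\zeta=\exp(\zeta_1X_1+\zeta_2X_2)$. Let $M_ru(x)$ be the mean of $u(\Phi_\zeta x)$ over $|\zeta|<r$. The maps $\zeta\mapsto\Phi_\zeta x$, $x\in M$, form a compact family of embeddings of a small disc. By the trace and Sobolev theorems there is $q>2$ such that the $L^q$ norm of $\zeta\mapsto u(\Phi_\zeta x)$ on this disc is $\lesssim\|u\|_t$. Hence $\sup|M_ru|\le C_r\|u\|_t$. The identity
\begin{equation}\label{eq:flow}
u(\Phi_\zeta x)-u(x)=\int_0^1(\zeta_1X_1u+\zeta_2X_2u)(\Phi_{\theta\zeta}x)\,d\theta
\end{equation}
and H\"older's inequality give
\[
|M_ru(x)-u(x)|\lesssim\int_{|\zeta|<r}\frac{(|X_1u|+|X_2u|)(\Phi_\zeta x)}{|\zeta|}\,d\zeta\lesssim\|u\|_{S^t}.
\]
This proves the first inequality. Since $\Phi_\zeta$ preserves volume and has inverse $\Phi_{-\zeta}$, the operator $M_r$ is symmetric. By duality, $\|M_ru\|_{-t}\le C_r\|u\|_{L^1}$. Finally, \eqref{eq:flow} gives $\|u-M_ru\|_{-t}\lesssim r\|u\|_{S^{-t}}$, and we take $r$ small.
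\end{proof}

\begin{lemma}\label{lm:measure}
Let $m$ be a probability measure on $M$ such that $\int A_sf\,dm\ge0$ for all smooth $f\ge0$. Then $m\in S^{-t}$ for every $t>1/2$.
\end{lemma}

\begin{proof}
For $0<\eps<1$ put $J=(1-\eps\Delta)^3$ and $Q=\Lambda^{-t}J^{-1}$. Both $J^{-1}$ and $Q$ preserve positivity, being superpositions of heat operators. For $1\le j\le3$, the commutator $[\Delta^j,L_s]$ has order $2j$, while $\eps^jJ^{-1}$ gains $2j$ derivatives uniformly in $\eps$. Hence $Q^{\pm1}L_sQ^{\mp1}-L$ is bounded on $L^2$ uniformly in $\eps$, for each $s$.

Since $m\in H^{-2}$, we have $v:=Qm\in H^4$ and $0\le Qv\in C^2$. Therefore
\[
0\le\int A_sQv\,dm=-\re\left(Q^{-1}L_sQv,\,QL_{1-s}Q^{-1}v\right)\le-\frac12\|Lv\|_0^2+C\|v\|_0^2.
\]
As $v$ is real, this means $\|J^{-1}m\|_{S^{-t}}\lesssim\|J^{-1}m\|_{-t}$. Since $\|J^{-1}m\|_{L^1}=1$, Lemma \ref{lm:Morrey} shows that $J^{-1}m$ stays bounded in $S^{-t}$ as $\eps\to0$.
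\end{proof}

\subsection{A maximum principle}

The main object of this section is the real nonlocal operator
\[
G_s:=A_s-\lambda\Lambda.
\]
It maps $S^t$ boundedly to $S^t_*$. Indeed, $\Lambda$ is a combination of $T,L,\bar L,1$ with coefficients in $\Psi^0$, and $\lambda T$ maps $S^t$ to $S^t_*$ by \eqref{eq:bracket}. The formula
\[
\Lambda-R=\frac1{2\sqrt\pi}\int_0^\infty(1-e^{r\Delta})e^{-R^2r}r^{-3/2}dr
\]
yields, for real $u$ and convex $\varphi$,
\begin{equation}\label{eq:convex}
(\Lambda-R)\varphi(u)\le\varphi'(u)(\Lambda-R)u,\ \ \ \ |(\Lambda-R)u|\le\frac{\sup|\Delta u|}{2R}
\end{equation}
(cf. \cite{CC} for the first inequality). With $\varphi(u)=u^2$, we obtain
\begin{equation}\label{eq:coercive}
-\re(G_{1/2}u,u)\ge\frac12\|L_{1/2}u\|_0^2+\frac12\|\bar L_{1/2}u\|_0^2-\frac{\sup|\Delta\lambda|}{4R}\|u\|_0^2.
\end{equation}
Since $G_s-G_{1/2}$ is a combination of $L,\bar L,1$, it follows that, locally uniformly in $s$,
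\begin{equation}\label{eq:energy}
-\re(G_su,u)\ge c\|u\|_{S^0}^2-C\|u\|_0^2.
\end{equation}

Let $\omega=\mathrm{const}-|z|^2\ge1$ on $M$. Then $A_0\omega\le-1/4+C\lambda$. In view of \eqref{eq:convex}, we may fix $R$ so large that
\begin{equation}\label{eq:omega}
A_0\omega-\Lambda(\lambda\omega)\le-1/8.
\end{equation}
The left side is the transpose of $G_1$ applied to $\omega$.

\begin{lemma}\label{lm:MP}
Let $u\in S^0$ be real and $\mu\ge0$. Inequalities are in the sense of distributions.
\begin{enumerate}
\item[$(1)$] If $(G_s-\mu\lambda)u\ge0$, then $(G_s-\mu\lambda)u_+\ge0$.
\item[$(2)$] Let $0<s\le1$ and $G_su\ge0$. If $u$ is bounded, or if $s=1/2$, then $u\le0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $G=G_s-\mu\lambda$ and $\varphi(u)=(u+\sqrt{u^2+\eps^2})/2$, so that $|\varphi-u\varphi'|\le\eps$. For smooth $u$ and a test function $f\ge0$, the chain rule and \eqref{eq:convex} give
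\[
(G\varphi(u),f)\ge(Gu,\varphi'(u)f)-\eps\int|G1|f.
\]
Since $\varphi'$ and $\varphi''$ are bounded, this extends to $u\in S^0$ by approximation. The first term on the right is nonnegative, and we let $\eps\to0$.

(2) By (1) we may assume $u\ge0$. Put $p=1/s\ge1$. For smooth $v>0$, \eqref{eq:exp} and \eqref{eq:convex} show that $pv^{p-1}G_sv\le G_1v^p$. Hence \eqref{eq:omega} gives
\[
p\,(G_sv,\omega v^{p-1})\le-\frac18\int v^p.
\]
Take $v=e^{\Delta/j}u+\eps$ and let $j\to\infty$. Under either hypothesis, $v^{p-1}\to(u+\eps)^{p-1}$ in $S^0$. Since $G_s(u+\eps)\ge\eps G_s1$, we get $\int(u+\eps)^p\le C\eps$, so that $u=0$.
\end{proof}

\subsection{Compact error terms}

The field $iT$ is a real unit vector field orthogonal to the complex tangent space. Let $\tau$ and $\sigma_L$ be the principal symbols of $T$ and $L$. Then $\tau$ is real and $|\xi|^2=\tau^2+c|\sigma_L|^2$ for a constant $c>0$. Put $\Sigma=\{\sigma_L=0\}\subset T^*M\setminus0$ and $\Sigma^\pm=\Sigma\cap\{\pm\tau>0\}$.

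\begin{lemma}\label{lm:compact}
Let $Q\in\Psi^m$ have principal symbol $q$.
\begin{enumerate}
\item[$(1)$] If $q=0$ at all points of\/ $\Sigma$ over $\W$, then $Q:S^t\to H^{t-m}$ and $Q:H^t\to S_*^{t-m}$ are compact.
\item[$(2)$] If $q=c_\pm|\xi|^m$ near $\Sigma^\pm$ for some constants $c_\pm$, then $QL_s-L_{s+m}Q$ and $Q\bar L_s-\bar L_{s+m}Q$ satisfy the hypothesis of\/ $(1)$, and $QG_s-G_{s+m}Q:S^t\to S_*^{t-m}$ is compact.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $b_\pm\in C^\infty(M)$ be the values of $q$ at the unit covectors of $\Sigma^\pm$. By Taylor's formula,
\[
Q=Q_+b_++Q_-b_-+Q_1L+Q_2\bar L+Q_3,\ \ \ Q_\pm\in\Psi^m,\ \ Q_1,Q_2,Q_3\in\Psi^{m-1}.
\]
By Rellich's theorem and conjugation with $\Lambda^t$, it remains to see that $b_\pm:S^0\to L^2$ is compact. Now $b_\pm$ is a uniform limit of smooth functions $b$ supported in $M\setminus\W$, and these satisfy the subelliptic estimate $\|bu\|_{1/2}\lesssim\|u\|_{S^0}$. The second assertion follows by duality.

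(2) On $\Sigma$ we have $dq=mq\,d\tau/\tau$. By \eqref{eq:TL}, the principal symbol of $[Q,L]$ is $maq$ there, and similarly for $\bar L$. This proves the first assertion, which implies that $QA_s-A_{s+m}Q$ is compact. Finally, the principal symbol of $[Q,\lambda\Lambda]\in\Psi^m$ vanishes over $\W$.
\end{proof}

Taking $Q=\Lambda^m$, we see that \emph{the semi-Fredholm property and the index of $G_s:S^t\to S^t_*$ depend only on $s+t$}. In what follows, $[u]$ stands for a finite sum of terms $\|Ku\|$, where $K$ is a compact operator defined on $S^t$.

\begin{lemma}\label{lm:micro}
Let $\Gamma\in\Psi^0$ be microsupported in $\{\tau>0\}$ and $t\in\mathbb R$. Then for $u\in C^\infty(M)$,
\[
\|\Gamma u\|_{S^t}\lesssim\|Lu\|_t+\|u\|_t,\ \ \ \ \|\Gamma u\|_t\lesssim\|L_1\Gamma u\|_t+[u].
\]
\end{lemma}

\begin{proof}
We use Kohn's weights $\varphi=\kappa|z|^2$. Integration by parts and \eqref{eq:factor} give
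\[
\|L_{1/2}v-vL\varphi\|_0^2=\|\bar L_{1/2}v+v\bar L\varphi\|_0^2+2\re(\lambda Tv,v)+2\int|v|^2A_0\varphi.
\]
Take $v=e^\varphi\Lambda^t\Gamma u$. Near the microsupport of $\Gamma$, the operator $T$ agrees with a fixed operator in $\Psi^1$ with nonnegative principal symbol. The sharp G\aa rding inequality gives
\[
\re(\lambda Tv,v)\ge-C\|v\|_0^2-C_\kappa\|u\|_{t-1}^2,
\]
where $C$ is independent of $\kappa$. The first estimate follows with $\kappa=0$. Next, $A_0\varphi\ge\kappa/4-C\kappa\lambda$ and
\[
L_{1/2}v-vL\varphi=e^\varphi L_{1+t}\Lambda^t\Gamma u-(t+1/2)av.
\]
Fixing a large $\kappa$, we get $\|v\|_0\lesssim\|L_{1+t}\Lambda^t\Gamma u\|_0+\|\lambda v\|_0+\|u\|_{t-1}$. Now apply Lemma \ref{lm:compact}.
\end{proof}

\subsection{An a priori estimate}

We shall use the following classical facts.
\begin{itemize}
\item[(a)] For $k\ge0$, the Poisson operator $E$ is an isomorphism from $H^{k-1/2}$ onto the harmonic functions in $W^k(\Omega)$. The Dirichlet-to-Neumann operator lies in $\Psi^1$ and has principal symbol $|\xi|$. The operator $B:=E^*E$ lies in $\Psi^{-1}$, is invertible, and has principal symbol $1/(2|\xi|)$ (cf. \cite{BdM,LM}).
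\item[(b)] For $k\ge0$ and every $\bar\partial$-closed $(0,1)$-form $f\in W^k(\Omega)$, there is a solution of $\bar\partial U=f$ with $\|U\|_{W^k}\le C_k\|f\|_{W^k}$ (Kohn \cite{Kohn73}; see \cite[Chapter 5]{StraubeBook}).
\end{itemize}

\begin{lemma}\label{lm:distance}
Let $k\ge0$, $t=k-1/2$, and let $Q\in\Psi^1$ be microsupported in $\{\tau>0\}$. For $u\in C^\infty(M)$ and $F=Qu$, there exists a holomorphic function $h\in W^k(\Omega)$ with
\[
\|EF-h\|_{W^k}\lesssim\|\bar LF\|_{S^t_*}+\|u\|_{t-1}.
\]
\end{lemma}

\begin{proof}
We first claim that for every distribution $f$ on $M$,
\begin{equation}\label{eq:dbarE}
\frac{\partial Ef}{\partial\bar z_j}=E(Q_j\bar Lf+R_jf),
\end{equation}
where $Q_j\in\Psi^0$, and $R_j\in\Psi^1$ is microsupported in $\{\tau<0\}$. Write $\partial/\partial\bar z_j=\rho_{\bar j}\bar\nu+c_j\bar L$ on $M$, and put $V=(\bar\nu Ef)|_M$. Since $Ef$ is harmonic, $\sum_j\partial_jE(\rho_{\bar j}V+c_j\bar Lf)=0$. Restricted to $M$, this reads $Q'V=Q''\bar Lf$, where $Q',Q''\in\Psi^1$ and $Q'$ has principal symbol $(|\xi|+\tau)/4$. Thus $Q'$ is elliptic off $\Sigma^-$, and a microlocal parametrix gives \eqref{eq:dbarE}.

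Choose $\Gamma_1\in\Psi^0$, microsupported in $\{\tau>0\}$ and microlocally equal to the identity near the microsupport of $Q$. Put $g=\bar LF$. By Lemma \ref{lm:micro} for $\Gamma_1^*$,
\[
|(\Gamma_1g,f)|\lesssim\|g\|_{S^t_*}(\|Lf\|_{-t}+\|f\|_{-t}),\ \ \ \forall\,f\in C^\infty(M).
\]
The Hahn-Banach theorem gives $\Gamma_1g=\bar Lv+v_0$ with $\|v\|_t+\|v_0\|_t\lesssim\|g\|_{S^t_*}$. The distribution $F_1=F-\Gamma_1v$ satisfies
\[
\bar LF_1=(1-\Gamma_1^2)g+\Gamma_1v_0+[\Gamma_1,\bar L]v.
\]
The operators $(1-\Gamma_1^2)\bar LQ$, $R_jQ$ and $R_j\Gamma_1$ are smoothing. Hence \eqref{eq:dbarE} yields $\|\bar\partial EF_1\|_{W^k}\lesssim\|g\|_{S^t_*}+\|u\|_{t-1}$. Solve $\bar\partial U=\bar\partial EF_1$ by (b) and take $h=EF_1-U$. Then $EF-h=E\Gamma_1v+U$ has the required bound.
\end{proof}

\begin{proposition}\label{prop:Fredholm}
If $P$ is bounded on $W^k(\Omega)$, then there is $\eps>0$ such that $G_s:S^t\to S^t_*$ is Fredholm of index zero whenever $1/2\le s+t\le k+1/2+\eps$.
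\end{proposition}

\begin{proof}
Let $0\le k'\le k$ and $t=k'-1/2$. By interpolation, $P$ is bounded on $W^{k'}(\Omega)$. Choose $\Gamma$ as in Lemma \ref{lm:micro} with principal symbol $1$ near $\Sigma^+$. For $u\in C^\infty(M)$ put
\[
F:=B^{-1}LB\Gamma u.
\]
An $L^2$ holomorphic function has the form $Ef$ with $f\in H^{-1/2}$ and $\bar Lf=0$, and then $(EF,Ef)_\Omega=(LB\Gamma u,f)=0$. Thus $PEF=0$. With $h$ as in Lemma \ref{lm:distance}, we have $EF=(1-P)(EF-h)$, so that
\begin{equation}\label{eq:F}
\|F\|_t\lesssim\|\bar LF\|_{S^t_*}+[u].
\end{equation}
By Lemma \ref{lm:compact}, $\|F-L_1\Gamma u\|_t\le[u]$. Hence \eqref{eq:F} and Lemma \ref{lm:micro} give
\[
\|\Gamma u\|_t\lesssim\|\bar LL_1\Gamma u\|_{S^t_*}+[u].
\]
Since $|\xi|-\tau=c|\sigma_L|^2/(|\xi|+\tau)$, we can write $(\Lambda-T)\Gamma=\bar LQ_{-1}L+Q_0$ with $Q_j\in\Psi^j$. Thus $\lambda(\Lambda-T)\Gamma:S^t\to S^t_*$ is compact. By \eqref{eq:factor}, \eqref{eq:normal} and Lemma \ref{lm:compact}, the operators $\bar LL_1\Gamma$, $G_1\Gamma$ and $\Gamma G_1$ therefore agree modulo compact operators. We conclude that
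\[
\|\Gamma u\|_t\lesssim\|G_1u\|_{S^t_*}+[u].
\]
As $G_1$ is real, the same holds for $\bar\Gamma u:=\overline{\Gamma\bar u}$. The principal symbol of $1-\Gamma-\bar\Gamma$ vanishes on $\Sigma$, so it also holds for $u$ in place of $\Gamma u$. Finally, \eqref{eq:energy} for $G_{1+t}$ and $\Lambda^tu$ gives
\[
\|u\|_{S^t}\lesssim\|G_1u\|_{S^t_*}+\|u\|_t+[u]\lesssim\|G_1u\|_{S^t_*}+[u].
\]

It follows that $G_s:S^0\to S^0_*$ has closed range and finite dimensional kernel for $1/2\le s\le k+1/2$. Such operators form an open set on which the index is locally constant. It remains to show that $G_{1/2}-\mu$ has index zero for small $\mu>0$. Increasing $R$ changes this operator by an element of $\Psi^{-1}$, which is compact. For large $R$ it is invertible, by \eqref{eq:coercive} and the Lax-Milgram theorem.
\end{proof}

\section{Proofs of Theorem \ref{th:general}, Corollary \ref{cor:weighted} and Theorem \ref{th:null}}

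Both theorems will be reduced to the following

\begin{proposition}\label{prop:reduction}
Let $s>0$, and suppose that $P$ is bounded on $W^s(\Omega)$. Suppose also that for some $\mu\ge0$, every bounded real $u\in S^0$ with $(G_s-\mu\lambda)u\ge0$ is nonpositive. Then $\eta(\Omega)>s/(s+1)$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:Fredholm} and Lemma \ref{lm:compact}, $G:=G_s-\mu\lambda$ is Fredholm of index zero from $S^t$ to $S^t_*$ for some $t>1/2$. Functions in $S^t$ are bounded by Lemma \ref{lm:Morrey}, so $G$ is injective, hence invertible. Let $u\in S^t$ solve $Gu=-1$. By hypothesis $u\ge0$. Choose smooth $u_j\ge0$ with $u_j\to u$ in $S^t$.

Suppose that no smooth $f>0$ satisfies $A_sf<0$ on $\W$. Then $\W\neq\emptyset$, and the convex cone $\{A_sf|_\W:f>0\}$ misses the open cone of negative functions in $C(\W)$. By the Hahn-Banach theorem there is a probability measure $m$ on $\W$ such that $\int A_sf\,dm\ge0$ for all smooth $f\ge0$. By Lemma \ref{lm:measure}, $m\in S^{-t}$. Since $\lambda=0$ on $\W$,
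\[
0\le\int A_su_j\,dm=\int Gu_j\,dm\longrightarrow(Gu,m)=-1,
\]
which is absurd. So Proposition \ref{prop:DF}(2) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:general}]
Take $s=\min\{k,1\}$ and $\mu=0$. By interpolation and Lemma \ref{lm:MP}(2), the hypotheses of Proposition \ref{prop:reduction} are satisfied.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:weighted}]
Since $P$ is self-adjoint, \eqref{eq:weighted} also holds with the weight $\delta_\Omega^{-\alpha}$. The fractional Hardy inequality gives $\int_\Omega|f|^2\delta_\Omega^{-\alpha}\lesssim\|f\|_{W^{\alpha/2}}^2$, and the reverse inequality holds for harmonic functions (cf. \cite{BC}). Thus Theorem \ref{th:general} applies with $k=\alpha/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:null}]
We may assume $k>1$. Let us call $s\in I:=[1/2,k]$ \emph{good} if there is $\mu\ge0$ such that every real $u\in S^0$ with $(G_s-\mu\lambda)u\ge0$ is nonpositive. By Lemma \ref{lm:MP}(2), $1/2$ is good. In view of Proposition \ref{prop:reduction}, it suffices to find $c>0$ such that every point of $I$ within distance $c$ of a good point is good.

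By Proposition \ref{prop:Fredholm}, each $s\in I$ has a constant $C_1$ such that
\begin{equation}\label{eq:essential}
\limsup_j\|v_j\|_{S^0}\le C_1\limsup_j\|G_sv_j\|_{S^0_*}\ \ \ \text{whenever }v_j\rightharpoonup0\text{ in }S^0.
\end{equation}
The constant $2C_1$ works for all nearby $s$, so we may take $C_1$ independent of $s\in I$.

Suppose that $s$ is good, with constant $\mu$, while $s'\in I$ is not. By Lemma \ref{lm:MP}(1) there are $u_j\in S^0$ with
\[
u_j\ge0,\ \ \ \|u_j\|_0=1,\ \ \ (G_{s'}-j\lambda)u_j\ge0.
\]
Pairing with $u_j$ and using \eqref{eq:energy}, we get $\|u_j\|_{S^0}^2+j\int\lambda u_j^2\le C$, with $C$ independent of $s'$ and $j$. Since $\lambda>0$ almost everywhere, $u_j\rightharpoonup0$ in $S^0$. Thus $f_j:=(G_s-G_{s'})u_j$ tends weakly to zero, and $\|f_j\|_{S^0_*}\le C_2|s-s'|$ with $C_2$ independent of $s,s'$.

The operator $G_s-\mu\lambda:S^0\to S^0_*$ is injective and of index zero. Let $v_j$ solve $(G_s-\mu\lambda)v_j=f_j$. Then $v_j\rightharpoonup0$ in $S^0$, so $\lambda v_j\to0$ in $L^2$. For $j\ge\mu$ we have $(G_s-\mu\lambda)(u_j-v_j)\ge0$, hence $0\le u_j\le v_j$. Now \eqref{eq:essential} gives $1\le C_1C_2|s-s'|$, which completes the proof.
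\end{proof}

\section{Poincar\'e type inequalities on a perturbed worm domain}\label{sec:worm}

\subsection{A spectral gap for affine maps}

The point of the next lemma is that $2n$ maps close to the identity control frequencies as large as $e^{cn^2}$.

\begin{lemma}\label{lm:gap}
For all large $n$ and all $0<\eps<1$ there exist $p_{n+1},\dots,p_{2n}\in[1,1+\eps^2]$ with the following property. Put $p_j=1$ and $q_j=3^j\eps$ for $1\le j\le n$, let $q_{n+1},\dots,q_{2n}\in\mathbb R$ be arbitrary, and set $\pi_jf(x)=\sqrt{p_j}\,f(p_jx+q_j)$. Then
\[
\|f\|^2\le\frac{144}n\sum_{j=1}^{2n}\|g-\pi_jf\|^2
\]
for all $f,g\in L^2(\mathbb R)$ such that $\hat f$ is supported in $\{2\pi\eps^{-3}\le|\xi|\le e^{n^2/3000}\}$.
\end{lemma}

\begin{proof}
Let $F(t)=n^{-1}\sum_{j=1}^ne^{i3^jt}$. If $|F(t)|\ge1/4$, then $\sum_j\cos(3^jt+l\pi/2)\ge n/6$ for some $l\in\{0,1,2,3\}$, so that
\[
\prod_{j=1}^n\left(1+\frac1{12}\cos(3^jt+l\pi/2)\right)\ge e^{n/144}.
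\]
These Riesz products have mean $1$. Hence $\{|F|\ge1/4\}$ has density at most $8e^{-n/144}$ in any interval of length at least $2\pi$.

Choose $p_{n+1},\dots,p_{2n}$ independently and uniformly in $[1,1+\eps^2]$. Fix $t$ in the set $J=\{2\pi\eps^{-2}\le|t|\le e^{n^2/3000}\}$. The probability that $|F(p_jt)|\ge1/4$ for at least $n/16$ indices $j>n$ is at most $2^n(8e^{-n/144})^{n/16}$. Take a $3^{-n}/8$-net of $J$ with $O(3^ne^{n^2/3000})$ points. Since $16\cdot144<3000$, for large $n$ there is a choice of the $p_j$ for which this event occurs at no point of the net. As $|F'|\le3^n$, it follows that
\begin{equation}\label{eq:count}
\#\{j>n:|F(p_jt)|\ge1/2\}\le n/16,\ \ \ \forall\,t\in J.
\end{equation}

Let $\|f\|=1$, $d^2=n^{-1}\sum_j\|g-\pi_jf\|^2$ and $S=\{\xi:|F(\eps\xi)|\ge1/2\}$. We use the unitary Fourier transform. The mean of $\pi_1,\dots,\pi_n$ is the multiplier $F(\eps\xi)$, so $\|\hat g\|_{L^2(\mathbb R\setminus S)}\le1/2+d$. By \eqref{eq:count},
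\[
\frac1n\sum_{j>n}\int_S|\widehat{\pi_jf}|^2=\frac1n\sum_{j>n}\int1_S(p_j\xi)|\hat f(\xi)|^2\le\frac1{16},
\]
so $\|\hat g\|_{L^2(S)}\le1/4+d$. Since $\|g\|\ge1-d$, we obtain $d\ge1/12$.
\end{proof}

\subsection{Twisted graphs}

We use the coordinates $\zeta=\zeta_1+i\zeta_2\in\mathbb C/i\mathbb Z$ and $w\in\mathbb C$ for the point $(e^{2\pi\zeta},w)\in\mathbb C^2$. From now on, $\partial_j=\partial/\partial\zeta_j$ and $\Delta=\partial_1^2+\partial_2^2$. Given a real function $\theta(\zeta)$, put
\[
x+iy:=e^{-i\theta}w,\ \ \ \ (\alpha_1,\alpha_2):=(-\partial_2\theta,\partial_1\theta).
\]
On a graph $y=F(\zeta,x)$ with coordinates $(\zeta,x)$, the $(0,1)$ tangent space is spanned by $Y_1+iY_2$, where $Y_j=\partial_j-b_j\partial_x$. The condition $(Y_1+iY_2)w=0$ determines the real functions $b_j$:
\begin{equation}\label{eq:b}
(1+i\partial_xF)(b_1+ib_2)=(\alpha_1+i\alpha_2)(x+iF)+i(\partial_1+i\partial_2)F.
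\end{equation}
By \eqref{eq:bracket}, the Levi form of $\{y>F\}$ is a positive multiple of $\LL(F):=Y_1b_2-Y_2b_1$.

Now let $F=\phi(\zeta)$. Then $b_j=\alpha_jx+\beta_j$, where $\beta_1=-(\partial_2+\alpha_2)\phi$ and $\beta_2=(\partial_1+\alpha_1)\phi$. Define
\[
\BB_s:=(Y_1-s\alpha_1)^2+(Y_2-s\alpha_2)^2.
\]
Its transpose for Lebesgue measure is $\BB_{1-s}$. Regarding $\alpha,\beta$ as $1$-forms, we have
\begin{equation}\label{eq:curvature}
d\alpha=\Delta\theta\,d\zeta_1\wedge d\zeta_2,\ \ \ d\beta+\alpha\wedge\beta=\BB_{-1}\phi\,d\zeta_1\wedge d\zeta_2,\ \ \ \LL(\phi)=x\Delta\theta+\BB_{-1}\phi.
\end{equation}
By \eqref{eq:b}, the variation of $(b_1,b_2)$ at $\phi$ in a direction $g(\zeta,x)$ is $(\dot b_1,\dot b_2)=(-(Y_2+\alpha_2)g,(Y_1+\alpha_1)g)$. The variation of $\LL$ is $(Y_1+\alpha_1)\dot b_2-(Y_2+\alpha_2)\dot b_1$. Hence on compact sets, for $\|g\|_{C^2}\le1$,
\begin{equation}\label{eq:variation}
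\LL(\phi-g)=\LL(\phi)-\BB_{-1}g+O(\|g\|_{C^2}^2).
\end{equation}

The computations of \S\,\ref{sec:index} are local, so we may apply them in the coordinates $(\zeta,w)$ to $\rho_0:=\phi-y$. Since $\partial\rho_0/\partial w=ie^{-i\theta}/2$, on the graph we have
\[
L=\frac i4e^{-i\theta}(Y_1-iY_2),\ \ \ \ a\equiv-\frac i4e^{-i\theta}(\alpha_1-i\alpha_2)\mod\lambda.
\]
As $(Y_1+iY_2)e^{-i\theta}=-(\alpha_1+i\alpha_2)e^{-i\theta}$, it follows that for a pseudoconvex graph,
\begin{equation}\label{eq:AB}
16A_s=\BB_s\ \ \ \text{at weakly pseudoconvex points}.
\end{equation}

\subsection{The domain}

Fix a positive integer $\ell$ and let $\mathcal A=\{|\zeta_1|<2\ell\}\subset\mathbb C/i\mathbb Z$. If $\theta=\zeta_1$, the Dirichlet eigenvalues of $\BB_s$ on functions of $\zeta\in\mathcal A$ are
\[
-(\pi j/4\ell)^2+(2\pi il-s)^2,\ \ \ j\ge1,\ l\in\mathbb Z.
\]
They are nonzero if $s$ is rational. Thus for fixed rational $s$, the Dirichlet problem for $\BB_s$ on $\mathcal A$ is uniquely solvable, with uniform $L^p$ and Schauder estimates, whenever $\theta-\zeta_1$ is small in $C^3$.

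Let $m_0$ be a large integer. For $m\ge m_0$ put
\[
n_m=2^{5m},\ \ \ r_m=\exp(-2^{8m}),\ \ \ \eps_m=\exp(-2^{9m}).
\]
A square of generation $m$ is a dyadic square $Q\subset\{|\zeta_1|\le\ell\}$ of side $2^{-m}$. Its \emph{core} $Q_c$ is the closed concentric square of side $2^{-m-2}$. We define \emph{holes} by induction on $m$. Call $Q$ \emph{free} if $Q_c$ meets no hole of an earlier generation. In this case, divide the horizontal midline of $Q_c$ into $2n_m+1$ equal parts. The open discs $D_1,\dots,D_{2n_m}$ of radius $r_m$ about the division points, numbered from left to right, are holes of generation $m$.

Let $r_D$ denote the radius of a hole $D$, and $\mathcal D$ the union of all holes. There are at most $4\ell\,2^{7m}$ holes of generation $m$, so
\begin{equation}\label{eq:capacity}
\sum_D\frac1{\log(1/r_D)}\le8\ell\,2^{-m_0}.
\end{equation}
The holes are disjoint. Cores of consecutive generations are also disjoint, so the core of a free square of generation $m$ meets only its own holes and holes of generations $\ge m+2$.

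The centre of a hole lies on a horizontal grid line of every later generation. So if the core of a square $Q$ of generation $m$ meets an earlier hole $D$, then $r_D\ge3\cdot2^{-m-3}$, and $Q$ lies within distance $\min\{4r_D,2^{1-m}\}$ of $D$. Since $\sum r_D^2<\infty$, the union $\mathcal E_m$ of all non-free squares of generations $\ge m$ satisfies
\begin{equation}\label{eq:bad}
|\mathcal E_m\setminus\mathcal D|\to0\ \ \ (m\to\infty).
\end{equation}

Fix a smooth function of integral $1$ which is positive in the unit disc and zero outside. Let $\psi_D$ be its rescaling to $D$ with integral $1$. We define $\theta$ and $\phi$ on $\mathcal A$ by
\begin{equation}\label{eq:data}
\Delta\theta=\sum_D\tau_D\psi_D,\ \ \ \BB_{-1}\phi=\sum_D\mu_D\psi_D,\ \ \ \theta-\zeta_1=\phi=0\ \text{ on }\partial\mathcal A,
\end{equation}
with coefficients chosen as follows. Let $Q$ be free of generation $m$. Take $p_j$ ($j\le2n$) and $q_j$ ($j\le n$) from Lemma \ref{lm:gap} with $n=n_m$ and $\eps=\eps_m$, and put $p_0=1$, $q_0=0$. First set
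\[
\tau_{D_j}=\log(p_j/p_{j-1}),\ \ \ 1\le j\le2n
\]
for all free squares. This determines $\theta$. When $m$ is given, a prime will indicate that the holes of generations $\ge m+2$ are omitted from \eqref{eq:data}. The form $\alpha'$ is closed on the part of $Q_c$ to the left of $D_{n+1}$. Let $h$ be its primitive there which vanishes at the midpoint $o$ of the left side of $Q_c$. Set
\begin{equation}\label{eq:mu}
\mu_{D_j}=\frac{q_j-q_{j-1}}{\int e^h\psi_{D_j}}\ \ (j\le n),\ \ \ \ \ \mu_{D_j}=\eps_m\ \ (j>n).
\end{equation}

For large $m_0$ we have $|\tau_D|\le\eps_m^2$, $|h|\le1/2$ and $\eps_m\le\mu_D\le2\cdot3^{n_m}\eps_m$. Thus generation $m$ contributes $O(\eps_m^{1/2})$ to the sums in \eqref{eq:data}, in each $C^l$ norm. It follows that $\theta$ and $\phi$ are smooth, that $\theta-\zeta_1$ and $\phi$ tend to zero in $C^3$ as $m_0\to\infty$, and that
\begin{equation}\label{eq:tail}
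\|\theta-\theta'\|_{C^2}+\|\phi-\phi'\|_{C^2}\lesssim\eps_{m+2}^{1/2}=\eps_{m+1}^{256}.
\end{equation}
By \eqref{eq:curvature}, $\LL(\phi)=\sum(\mu_D+x\tau_D)\psi_D$. For $|x|\le2$ this is positive over $\mathcal D$ and zero elsewhere.

It remains to close up the graph. Set $\sigma=\zeta_1^2/\ell^2+|w|^2-1$, which is strictly psh. Let $\chi(t)=e^{\kappa t-1/t}$ for $t>0$ and $\chi(t)=0$ for $t\le0$. If $\kappa\ge4$, then $\chi'\ge\kappa\chi$ and $\chi''\ge\kappa\chi'/2$. Put
\[
\rho=\rho_0+c\chi(\sigma),
\]
where $c\in[1,2]$ is a regular value of $-\rho_0/\chi(\sigma)$ on $\{0<\sigma<1\}$. For large $\kappa$ we have $\rho>0$ on $\{\sigma=1\}$, so $\{\sigma<1,\rho<0\}$ is smoothly bounded. Let $\Omega$ be its component whose boundary contains the solid torus $\{\rho_0=0,\sigma\le0\}$.

Pseudoconvexity of the graph gives $\HH_{\rho_0}(Z,Z)\ge-C|Z\rho_0|-C|\rho_0|$ for unit vectors $Z$ on $\{\sigma\le1\}$. At a boundary point with $\sigma>0$ we have $|\rho_0|=c\chi$, and a unit complex tangent vector satisfies $Z\rho_0=-c\chi'Z\sigma$. Hence
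\[
\HH_\rho(Z,Z)\ge c\chi'\left(\HH_\sigma(Z,Z)+\frac\kappa2|Z\sigma|^2-C|Z\sigma|-\frac C\kappa\right)>0
\]
if $\kappa$ is large. Thus $\Omega$ is pseudoconvex, with $\W=\{\rho_0=0,\ \sigma\le0,\ \zeta\notin\mathcal D\}$.

\subsection{The Poincar\'e inequality at high frequencies}

For a function $u(\zeta,x)$, let $\|u(\zeta)\|$ be the norm of $u(\zeta,\cdot)$ in $L^2(\mathbb R)$. Put $\nabla u=((Y_j-\alpha_j/2)u)_{j=1,2}$, and define $\nabla'u$ in the same way from $\theta',\phi'$. The operator $b_j\partial_x+\alpha_j/2$ is skew-symmetric on $L^2(\mathbb R)$. So we have the diamagnetic inequality
\begin{equation}\label{eq:dia}
\big|d\|u(\zeta)\|\big|\le\|\nabla u(\zeta)\|,
\end{equation}
and likewise for $\nabla'$.

\begin{lemma}\label{lm:Poincare}
Let $Q$ be free of generation $m$. Let $v(\zeta,x)$ be smooth, with Fourier transform in $x$ smooth and supported in $\{\eps_m^{-4}\le|\xi|\le2\eps_{m+1}^{-4}\}$. Then, with a numerical constant $C$,
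\[
\int_Q\|v\|^2\le C4^{-m}\int_Q\|\nabla'v\|^2.
\]
\end{lemma}

\begin{proof}
Write $n=n_m$ and $e=\int_Q\|\nabla'v\|^2$. Remove from $Q_c$ the vertical strips of width $2r_m$ containing its holes. There remain strips $V_0,\dots,V_{2n}$, each of area $\gtrsim4^{-m}/n$. Let $\Pi^+$ and $\Pi^-$ be the top and bottom quarters of $Q_c$.

Each comb $\Pi^\pm\cup V_0\cup\dots\cup V_{2n}$ is simply connected and meets no hole of generation $\le m+1$. By \eqref{eq:curvature}, it carries functions $h^\pm,g^\pm$ vanishing at $o$ such that $dh^\pm=\alpha'$ and $dg^\pm=e^{h^\pm}\beta'$. The function $x^\pm:=e^{h^\pm}x+g^\pm$ is annihilated by $Y_1'$ and $Y_2'$. Define $f^\pm$ by
\[
v(\zeta,x)=e^{h^\pm/2}f^\pm(\zeta,x^\pm).
\]
Then $\|f^\pm(\zeta)\|=\|v(\zeta)\|$ and $\|d_\zeta f^\pm(\zeta)\|=\|\nabla'v(\zeta)\|$.

On $V_j$, Stokes' theorem gives $h^--h^+=\sum_{i\le j}\tau_{D_i}=\log p_j$. Hence $x^--p_jx^+$ is constant there. For $j\le n$ this constant equals $\sum_{i\le j}\mu_{D_i}\int e^h\psi_{D_i}=q_j$, by Stokes' theorem for $e^h\beta'$ and \eqref{eq:mu}. For $j>n$ we take it as the definition of $q_j$. Thus $f^+=\pi_jf^-$ on $V_j$.

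Let $F^\pm\in L^2(\mathbb R)$ be the mean of $f^\pm$ over $\Pi^\pm$. For $\zeta\in V_j\cap\Pi^-$, let $\zeta^*$ be the corresponding point of $\Pi^+$ under vertical translation. Then
\[
\|F^+-\pi_jF^-\|\le\|F^+-f^+(\zeta^*)\|+\|f^+(\zeta^*)-f^+(\zeta)\|+\|f^-(\zeta)-F^-\|.
\]
Square, integrate in $\zeta$, and sum over $j$. The outer terms are controlled by the Poincar\'e inequality on $\Pi^\pm$, and the middle one by integration along vertical segments. We obtain
\[
\frac1n\sum_{j=1}^{2n}\|F^+-\pi_jF^-\|^2\lesssim e.
\]
Since $|h^-|\le1/2$, the spectrum of $F^-$ lies in $\{\eps_m^{-4}/2\le|\xi|\le4\eps_{m+1}^{-4}\}$. As $\log(1/\eps_{m+1})=o(n_m^2)$, Lemma \ref{lm:gap} applies for large $m_0$ and gives $\|F^-\|^2\lesssim e$. Hence $\int_{\Pi^-}\|v\|^2\lesssim4^{-m}e$. The conclusion follows from \eqref{eq:dia} and the Poincar\'e inequality for the function $\|v(\zeta)\|$ on $Q$.
\end{proof}

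\begin{proposition}\label{prop:embedding}
If $m_0$ is large, then the inclusion $S^0\subset L^2(\partial\Omega)$ is compact.
\end{proposition}

\begin{proof}
Let $u_j$ be smooth and weakly null in $S^0$. We have to show that $u_j\to0$ in $L^2$. By subellipticity this holds on compact subsets of $\partial\Omega\setminus\W$.

On $\partial\Omega\cap\{\sigma=0\}$, the vector $(Y_1\sigma,Y_2\sigma)$ is close to $(2\zeta_1/\ell^2,-2x^2)$, so it does not vanish. The one-dimensional Sobolev inequality along complex tangential curves gives $\int_{|\sigma|<\eps}|u_j|^2\lesssim\eps$. After a cut-off, we may therefore assume that all $u_j$ are supported in a fixed compact subset of $\{\sigma<0\}$. We regard them as functions of $(\zeta,x)$, supported in $\{|\zeta_1|<\ell,|x|<1\}$.

By \eqref{eq:dia}, the functions $\|u_j(\zeta)\|$ are bounded in $H^1(\mathcal A)\subset L^4(\mathcal A)$. Exhausting $\mathcal D$ by compact sets, we find that for each $m_1$,
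\begin{equation}\label{eq:small}
\limsup_j\int_{\mathcal E_{m_1}}\|u_j\|^2\lesssim|\mathcal E_{m_1}\setminus\mathcal D|^{1/2}.
\end{equation}
The part of $u_j$ with frequencies $|\xi|\le\Xi$ in $x$ tends to zero in $L^2$, for each fixed $\Xi$. Indeed, the full Fourier transforms of the $u_j$ tend to zero boundedly and pointwise, while $\partial_lu_j=Y_lu_j+b_l\partial_xu_j$ is bounded in $L^2(\mathcal A,H^{-1}(\mathbb R))$ for $l=1,2$.

Choose smooth functions $\chi_m(\xi)$ supported in $\{\eps_m^{-4}\le|\xi|\le2\eps_{m+1}^{-4}\}$, with $|\chi_m|+|\xi\chi_m'|\le C$ and $\sum\chi_m^2=1$ for large $|\xi|$. Let $u$ be one of the $u_j$ and put $v_m=\chi_m(-i\partial_x)u$. The commutator of $x\partial_x$ with this multiplier is the multiplier $-\xi\chi_m'$. Hence
\[
\sum_m\|\nabla v_m(\zeta)\|^2\lesssim\|\nabla u(\zeta)\|^2+\|u(\zeta)\|^2.
\]
Since $u$ is supported in $\{|x|<1\}$, we have $\|\partial_xv_m\|+\|x\partial_xv_m\|\lesssim\eps_{m+1}^{-4}\|u\|$. So \eqref{eq:tail} gives $\|(\nabla-\nabla')v_m(\zeta)\|\lesssim2^{-m}\|u(\zeta)\|$. Summing Lemma \ref{lm:Poincare} over the free squares, we get
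\[
\sum_{m\ge m_1}\int_{\mathcal A\setminus\mathcal E_{m_1}}\|v_m\|^2\lesssim4^{-m_1}\|u\|_{S^0}^2.
\]
Together with \eqref{eq:small}, this shows $\limsup_j\int_{\mathcal A}\|u_j\|^2\lesssim4^{-m_1}+|\mathcal E_{m_1}\setminus\mathcal D|^{1/2}$. Let $m_1\to\infty$ and use \eqref{eq:bad}.
\end{proof}

\section{Proof of Theorem \ref{th:example}}

Fix a rational number $0<\gamma<1$ with $(1+\gamma)/(2+\gamma)<1/2+\eps$. The following lemma says that holes of small capacity do not destroy the subsolutions of the unperturbed worm.

\begin{lemma}\label{lm:sub}
We can choose $\ell$ in \S\,\ref{sec:worm} so that for all large $m_0$ and $s\in\{-\gamma,-1\}$, the following holds. There are a constant $c_1>0$ and smooth functions $g_0(\zeta,x)$, $v_D(\zeta)$ with $\sum_Dr_D^3\|v_D\|_{C^2}<\infty$, such that every finite sum $g=g_0+\sum e_Dv_D$ with $0\le e_D\le1$ satisfies
\begin{enumerate}
\item[$(1)$] $g\le2$, $\{g\ge0\}\subset\{\zeta_1^2/\ell^2+x^2\le1/2\}$ and $|\{g>0\}|\ge c_1$;
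\item[$(2)$] $\BB_sg\ge c_1$ on $\{g\ge0\}$;
\item[$(3)$] $g<0$ over every hole $D$ with $e_D=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\theta=\zeta_1$ and $\phi=0$, the operator $\BB_s$ acts on functions of $(\zeta_1,x)$ as $\BB_s^0=\partial_1^2+(x\partial_x+s)^2$. Put
\[
f=e^{-b\zeta_1^2}(1+x^2)^{-d},\ \ \ b=\gamma^3/8,\ \ \ d=\gamma^2/4,\ \ \ t=\frac{x^2}{1+x^2}.
\]
For a constant $c$ we have $\BB_s^0(f-c)=s^2(f-c)+qf$, where
\[
q=4b^2\zeta_1^2-2b+4dt\left((d+1)t-1-s\right).
\]
Since $-s\ge\gamma$, we have $q\ge-2b-d\ge-\gamma^2/2$ everywhere, and $q>0$ outside a compact set. Choose $0<c<1$ so that $f>2c$ on that compact set. Then $g_0:=f-c$ satisfies $\BB_s^0g_0>0$ on the compact set $\{g_0\ge0\}$.

Dilations in $x$ commute with $\BB^0_s$. After such a dilation, we can choose $\ell$ and $0<c_1<1$ so that $\{g_0\ge-c_1\}\subset\{\zeta_1^2/\ell^2+x^2\le1/2\}$ and $\BB_s^0g_0\ge2c_1$ on $\{g_0\ge-c_1\}$. For large $m_0$ it follows that $\BB_sg_0\ge c_1$ on $\{g_0\ge-c_1\}$.

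Solve $\BB_sV_D=\psi_D$ and $\Delta V_D^0=\psi_D$ on $\mathcal A$ with zero boundary values. The Green potential $V_D^0$ is nonpositive, is bounded in $W^{1,3/2}$ uniformly in $D$, and is at most $(2\pi)^{-1}\log r_D+C$ on $D$. Thus $\BB_s(V_D-V_D^0)$ is bounded in $L^{3/2}$. Since $W^{2,3/2}\subset L^\infty$, we get $|V_D-V_D^0|\le C$, with $C$ independent of $m_0$. Schauder estimates give $\|V_D\|_{C^2}\lesssim r_D^{-3}$. Set
\[
v_D:=\frac{20\,V_D}{\log(1/r_D)}.
\]
Then $\BB_sv_D\ge0$, and $v_D\le-3$ on $D$ for large $m_0$. By \eqref{eq:capacity}, both $\sum\sup(v_D)_+$ and $\sum\|v_D\|_{L^1}$ tend to zero as $m_0\to\infty$. So for large $m_0$ we have $g\le g_0+c_1$, and $g$ is close to $g_0$ in $L^1_{\mathrm{loc}}$. All assertions follow, after decreasing $c_1$ if necessary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:example}]
Let $\Omega$ be the domain of \S\,\ref{sec:worm}, with $\ell$ as in Lemma \ref{lm:sub} and $m_0$ large. The part of the graph $y=\phi$ over $\{\zeta_1^2/\ell^2+x^2\le1/2\}$ then lies in $\partial\Omega\cap\{\sigma<0\}$.

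(1) This follows from Proposition \ref{prop:embedding} and Proposition \ref{prop:Matheos} in the appendix.

(2) The lower bound is given by Theorem \ref{th:general}. Suppose $\eta(\Omega)>(1+\gamma)/(2+\gamma)$. By Proposition \ref{prop:DF}(1) and \eqref{eq:AB}, there is a smooth function $u>0$ on $\partial\Omega\cap\{\sigma<0\}$ such that $\BB_{1+\gamma}u\le0$ for $\zeta\notin\mathcal D$. Apply Lemma \ref{lm:sub} with $s=-\gamma$, taking $e_D=1$ for the holes of generations $\le m$ and $e_D=0$ otherwise. Kato's inequality gives $\BB_{-\gamma}g_+\ge c_11_{\{g>0\}}$ in the sense of distributions. Since $\BB_{-\gamma}$ is the transpose of $\BB_{1+\gamma}$,
\[
c_1\int_{\{g>0\}}u\le\int g_+\,\BB_{1+\gamma}u\le C\sum_{r_D<r_m}|D|.
\]
The left side has a positive lower bound independent of $m$, while the right side tends to zero. This contradiction proves (2).

(3) Apply Lemma \ref{lm:sub} with $s=-1$. Take a continuous function $e:[0,\infty)\to[0,1]$ which is $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For $t>0$ put
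\[
g_t=g_0+\sum_De(t/r_D^{12})\,v_D.
\]
The sum is finite and depends continuously on $t$, and $\|g_t\|_{C^2}\lesssim t^{-1/4}$ for $t\le1$. If $\{g_t\ge0\}$ has a point over a hole $D$, then $r_D^{12}<t$, so that $\LL(\phi)\le r_D^{24}\le t^2$ at this point. By \eqref{eq:variation}, there is $t_0>0$ such that
\begin{equation}\label{eq:concave}
\LL(\phi-tg_t)\le t^2-c_1t+Ct^{3/2}<0\ \ \text{ on }\{g_t\ge0\},\ \ \ \forall\,0<t\le t_0.
\end{equation}
Consider the compact sets $K_t=\{\phi-tg_t\le y\le\phi\}$. We may assume that they lie in $\{\sigma<0\}$ for $t\le t_0$. Then $K_{t_0}$ contains a nonempty open set disjoint from $\overline\Omega$.

Let $U$ be a pseudoconvex neighbourhood of $\overline\Omega$. We claim that $K_{t_0}\subset U$. Since $g_t\le2$, we have $K_t\subset U$ for small $t$, and this condition is open in $t$. Suppose it fails for the first time at some $t\le t_0$. A point with $\phi-tg_t<y\le\phi$ lies in $K_{t'}$ for some $t'<t$, hence in $U$. So any $p\in K_t\setminus U$ lies on the graph $y=\phi-tg_t$, at a point where $g_t>0$, and $U$ contains the side $\{y>\phi-tg_t\}$ near $p$. By \eqref{eq:concave}, this side is strictly pseudoconcave at $p$. The continuity principle forces $p\in U$, a contradiction.
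\end{proof}

\section{Appendix: Compactness on the boundary and in the domain}

The following result is due to Matheos \cite{Matheos} (see also \cite[\S\,2.1]{CF}). We include a short proof.

\begin{proposition}\label{prop:Matheos}
Let $\Omega\subset\mathbb C^2$ be a smooth bounded pseudoconvex domain. If the inclusion $S^0\subset L^2(\partial\Omega)$ is compact, then $N$ is compact.
\end{proposition}

\begin{proof}
Consider the $(0,1)$-forms $u\in C^\infty(\overline\Omega)\cap\mathrm{Dom}(\bar\partial^*)$ with $\|\bar\partial u\|+\|\bar\partial^*u\|\le1$. By the density of smooth forms in the graph norm, it suffices to show that their coefficients $f$ form a relatively compact set in $L^2(\Omega)$. The Morrey-Kohn-H\"ormander formula and the maximal estimate in $\mathbb C^2$ (cf. \cite{Derridj}) give
\[
\|f\|+\|\bar\partial f\|+\|Lf\|\lesssim1.
\]
Since $\rho f$ vanishes on the boundary, we also have $\|d(\rho f)\|\lesssim\|\bar\partial(\rho f)\|\lesssim1$. In particular, we have relative compactness in $L^2_{\mathrm{loc}}(\Omega)$.

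Identify a collar of the boundary with $(0,c)\times M$, the first coordinate being $r=-\rho$. The fields $L,\bar L$ differ from their restrictions to $M$ by fields with coefficients $O(r)$. Thus $f$ is bounded in $L^2((0,c),S^0)$. Since $\partial_r+\bar\nu$ is tangent to the level sets of $r$, the derivative $\partial_rf$ is bounded in $L^2((0,c),H^{-1}(M))$. The Aubin-Lions lemma now gives relative compactness in $L^2((0,c)\times M)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALW} N. Alon, A. Lubotzky and A. Wigderson, \emph{Semi-direct product in groups and zig-zag product in graphs: connections and applications}, Proc. 42nd IEEE FOCS (2001), 630--637.

\bibitem{Ancona} A. Ancona, \emph{On strong barriers and an inequality of Hardy for domains in $\mathbb R^n$}, J. London Math. Soc. \textbf{34} (1986), 274--290.

\bibitem{Barrett} D. E. Barrett, \emph{Behavior of the Bergman projection on the Diederich-Forn\ae ss worm}, Acta Math. \textbf{168} (1992), 1--10.

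\bibitem{BC} B. Berndtsson and Ph. Charpentier, \emph{A Sobolev mapping property of the Bergman kernel}, Math. Z. \textbf{235} (2000), 1--10.

\bibitem{BdM} L. Boutet de Monvel, \emph{Boundary problems for pseudo-differential operators}, Acta Math. \textbf{126} (1971), 11--51.

\bibitem{CX} B.-Y. Chen and Y. Xiong, \emph{Real variable things in Bergman theory}, arXiv:2412.13854.

\bibitem{Christ} M. Christ, \emph{Global $C^\infty$ irregularity of the $\bar\partial$-Neumann problem for worm domains}, J. Amer. Math. Soc. \textbf{9} (1996), 1171--1214.

\bibitem{CF} M. Christ and S. Fu, \emph{Compactness in the $\bar\partial$-Neumann problem, magnetic Schr\"odinger operators, and the Aharonov-Bohm effect}, Adv. Math. \textbf{197} (2005), 1--40.

\bibitem{CC} A. C\'ordoba and D. C\'ordoba, \emph{A pointwise estimate for fractionary derivatives with applications to partial differential equations}, Proc. Natl. Acad. Sci. USA \textbf{100} (2003), 15316--15317.

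\bibitem{Derridj} M. Derridj, \emph{R\'egularit\'e pour $\bar\partial$ dans quelques domaines faiblement pseudo-convexes}, J. Differential Geom. \textbf{13} (1978), 559--576.

\bibitem{DF1} K. Diederich and J. E. Forn\ae ss, \emph{Pseudoconvex domains: bounded strictly plurisubharmonic exhaustion functions}, Invent. Math. \textbf{39} (1977), 129--141.

\bibitem{DF2} K. Diederich and J. E. Forn\ae ss, \emph{Pseudoconvex domains: an example with nontrivial Nebenh\"ulle}, Math. Ann. \textbf{225} (1977), 275--292.

\bibitem{Harrington} P. S. Harrington, \emph{Global regularity for the $\bar\partial$-Neumann operator and bounded plurisubharmonic exhaustion functions}, Adv. Math. \textbf{228} (2011), 2522--2551.

\bibitem{Kohn73} J. J. Kohn, \emph{Global regularity for $\bar\partial$ on weakly pseudo-convex manifolds}, Trans. Amer. Math. Soc. \textbf{181} (1973), 273--292.

\bibitem{Kohn99} J. J. Kohn, \emph{Quantitative estimates for global regularity}, in: Analysis and Geometry in Several Complex Variables (Katata, 1997), Birkh\"auser, 1999, 97--128.

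\bibitem{KN} J. J. Kohn and L. Nirenberg, \emph{Non-coercive boundary value problems}, Comm. Pure Appl. Math. \textbf{18} (1965), 443--492.

\bibitem{LM} J.-L. Lions and E. Magenes, \emph{Non-Homogeneous Boundary Value Problems and Applications I}, Springer, 1972.

\bibitem{Liu} B. Liu, \emph{The Diederich-Forn\ae ss index I: for domains of non-trivial index}, Adv. Math. \textbf{353} (2019), 776--801.

\bibitem{LS} B. Liu and E. J. Straube, \emph{Diederich-Forn\ae ss index and global regularity in the $\bar\partial$-Neumann problem: domains with comparable Levi eigenvalues}, arXiv:2207.14197.

\bibitem{Matheos} P. Matheos, \emph{Failure of compactness for the $\bar\partial$-Neumann problem for two complex dimensional Hartogs domains with no analytic disks in the boundary}, Ph.D. thesis, UCLA.

\bibitem{Sibony} N. Sibony, \emph{Une classe de domaines pseudoconvexes}, Duke Math. J. \textbf{55} (1987), 299--319.

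\bibitem{StraubeICM} E. J. Straube, \emph{Aspects of the $L^2$-Sobolev theory of the $\bar\partial$-Neumann problem}, Proc. ICM Madrid 2006, Vol. II; arXiv:math/0601128.

\bibitem{StraubeBook} E. J. Straube, \emph{Lectures on the $L^2$-Sobolev Theory of the $\bar\partial$-Neumann Problem}, European Mathematical Society, 2010.

\bibitem{WYZ} Q. Wang, Y. Yuan and X. Zhang, \emph{Analytic discs and compactness of the $\bar\partial$-Neumann operator}, arXiv:2609.01561.

\bibitem{Yum} J. Yum, \emph{CR-invariance of the Steinness index}, Math. Z. \textbf{297} (2021), 1043--1056.

\end{thebibliography}

\end{document}
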